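\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}

\title{Metric TSP is Hard to Approximate Within $36/35$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, unless $\NP=\RP$, no polynomial time algorithm approximates metric TSP within a factor of $36/35$. The largest factor previously ruled out was $111/110$, assuming $\mathsf{P}\ne\NP$.

Our reduction has no equation gadgets and no amplifiers. Linear equations are enforced by the fact that a tour has even degree at every vertex. Variables are rings of four-cycles, attached to the equations at random. A tour can cheat by letting a variable change its value along the ring. We count these ways of cheating with a $2\times2$ transfer matrix and show that the cheap ones are too few to help.
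\end{abstract}

\section{Introduction}

How well can the traveling salesperson problem (TSP) be approximated in polynomial time? In the metric version of the problem we are given symmetric distances between cities that obey the triangle inequality, and we want a shortest closed walk through all of the cities.

The algorithm of Christofides and Serdyukov \cite{Chr76,Ser78} has ratio $\frac32$. Karlin, Klein, and Oveis Gharan improved this to $\frac32-10^{-36}$, first with a randomized algorithm \cite{KKO21} and then with a deterministic one \cite{KKO22}. Gurvits, Klein, and Leake \cite{GKL24} brought the bound to $\frac32-10^{-34}$.

From the other side, Papadimitriou and Yannakakis \cite{PY93} showed that the problem is APX-hard. Papadimitriou and Vempala \cite{PV06} proved that it is NP-hard to approximate within any factor below $\frac{220}{219}$. This was raised to $\frac{185}{184}$ by Lampis \cite{Lam14}, to $\frac{123}{122}$ by Karpinski, Lampis, and Schmied \cite{KLS15}, and to $\frac{117}{116}$ by Chleb\'ik and Chleb\'ikov\'a \cite{CC22}. Most recently Nagda, Raghavan, and Thakurta \cite{NRT25} reached $\frac{111}{110}$ with a gadget found by computer search.

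The reductions since \cite{PV06} share a plan. They start from a system of linear equations modulo 2 and represent the equations by gadgets. They then use an expander-like graph, an \emph{amplifier}, to make sure that a tour never gains by treating two occurrences of a variable differently. Most of the length of the tour is spent on this guarantee, which is what keeps the gap small. We give up the guarantee and obtain the following.

\begin{theorem}\label{thm:main}
Unless $\NP=\RP$, no polynomial time algorithm, deterministic or randomized with bounded error, approximates metric TSP within a factor of $\frac{36}{35}$.
\end{theorem}

The excess over 1 therefore grows from about $0.9\%$ to about $2.9\%$, a larger multiple than that gained by all the steps since \cite{PV06} together. Two limitations should be stated. Our reduction is randomized, so we need the assumption $\NP\neq\RP$, which is stronger than $\mathsf P\ne\NP$. We also do not improve the upper bound, and the interval between $\frac{36}{35}$ and $\frac32$ remains wide.

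The same bound holds for path TSP, by taking the two endpoints to be copies of one city. It also holds for asymmetric TSP, where the factor obtained in \cite{KLS15} is $\frac{75}{74}$.

\subsection{High level proof overview}

We reduce from H{\aa}stad's problem \cite{Has01} of distinguishing nearly satisfiable systems of three-variable parity equations from systems in which only about half of the equations can be satisfied. We build a graph with edge lengths and view a tour as a connected Eulerian multigraph. The graph has two kinds of parts.
\begin{enumerate}
\item[(1)] A \emph{check} is a single vertex with three short edges, its \emph{taps}. A tour has even degree at the check, so the multiplicities of the three taps satisfy a parity equation.
\item[(2)] A \emph{gadget} is a four-cycle with two taps and two \emph{links}. The links join the gadgets of each variable into a ring. A gadget has two honest traversals, each of length 8. If all gadgets of a ring are traversed honestly, then they encode one bit and copy it to all of their taps. Any other traversal costs at least 2 more.
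\end{enumerate}
If there are $N$ gadgets, then there are $2N/3$ checks. A nearly satisfying assignment gives a tour of length about $8N$.

Now suppose that the system is far from satisfiable. A ring is a poor amplifier: by paying at two gadgets, a tour can flip the bit on an arbitrarily long stretch. However, we attach the taps to the checks at random. Any \emph{fixed} way of traversing the rings then satisfies all checks with probability about $2^{-2N/3}$. The number of traversals with extra length at most $0.2287N$ turns out to be smaller than $2^{2N/3}$ by an exponential factor. So with high probability none of them is a tour, and the gap is $8.2287/8>36/35$.

\medskip
\noindent{\bf Key Contributions.} The proof rests on two points.
\begin{itemize}
\item[(1)] Equations need no gadget, since degree parity already enforces them. Connectivity is needed only to copy a bit, and a single four-cycle does that (Lemma \ref{lem:cost}).
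\item[(2)] Consistency of the variables does not have to be enforced. It is enough that inconsistency has low entropy, and on a ring this entropy can be computed exactly (Lemma \ref{lem:transfer}).
\end{itemize}
Several ingredients are borrowed. Forcing a tour through an edge by subdividing it is used in \cite{Lam14,KLS15}, and small subgraphs with two intended traversals go back at least to \cite{PY93}. Splitting variables at random and taking a union bound over the assignments to the copies is Trevisan's method of degree reduction \cite{Tre01}. We apply the union bound to traversals weighted by their length, in the manner of the sphere covering bound in coding theory.

\medskip
\noindent{\bf Structure of the paper.} Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:cost} describes the reduction and bounds the length of a tour in terms of its edge parities. Section \ref{sec:yes} treats nearly satisfiable systems. The last two sections treat systems that are far from satisfiable. As a warmup, Section \ref{sec:balanced} handles tours for which half of the taps of each variable are odd. Section \ref{sec:general} removes this restriction and proves Theorem \ref{thm:main}.

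\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $G$ be a connected graph with positive edge lengths $c$, in which some vertices are designated as \emph{cities}. Shortest path distances in $G$ make the cities an instance of metric TSP. A \emph{tour} is a multiset $F$ of edges of $G$ such that every vertex has even degree in $F$ and all cities lie in one connected component of $F$. By Euler's theorem and shortcutting, the optimum $\OPT$ of the instance is the minimum of $c(F)$ over all tours. An edge is \emph{odd} or \emph{even} according to its multiplicity in $F$. In particular, an unused edge is even.

We write parity equations multiplicatively, as $x_ux_vx_w=s$ with $s\in\{\pm1\}$, distinct indices $u,v,w$, and variables ranging over $\{\pm1\}$. We abbreviate the signs $\pm1$ to $\pm$ in superscripts.

\subsection{Hardness of linear equations}

\begin{theorem}[H{\aa}stad \cite{Has01}]\label{thm:hastad}
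For every $\epsilon>0$, it is NP-hard to distinguish the following two cases for a system of equations of the form $x_ux_vx_w=s$.
\begin{itemize}
\item[] \textsc{Yes}: some assignment satisfies at least a $1-\epsilon$ fraction of the equations.
\item[] \textsc{No}: every assignment satisfies at most a $\frac12+\epsilon$ fraction of the equations.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:frac}
In the \textsc{No} case, for any numbers $a_v\in[-1,1]$, the average of $s\,a_ua_va_w$ over all equations is at most $2\epsilon$.
\end{lemma}
\begin{proof}
Choose the $x_v\in\{\pm1\}$ independently with $\E{x_v}=a_v$. An equation holds with probability $\frac12(1+s\,a_ua_va_w)$, and the average of these probabilities is at most $\frac12+\epsilon$.
\end{proof}

\subsection{Sampling without replacement}

\begin{lemma}\label{lem:iid}
Let $X$ be uniform over the vectors in $\{0,1\}^L$ with exactly $j$ ones, and let $Y\in\{0,1\}^L$ have independent coordinates of mean $j/L$. Then $\E{f(X)}\le(L+1)\E{f(Y)}$ for every $f\ge0$.
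\end{lemma}
\begin{proof}
The vector $X$ is distributed as $Y$ conditioned on having $j$ ones. Since $j$ is the most likely of the $L+1$ possible numbers of ones, this event has probability at least $1/(L+1)$.
\end{proof}

\section{Computing the length of a tour}\label{sec:cost}

Throughout we fix the constants
\[
\epsilon=10^{-6},\qquad k=10^6,\qquad \ell=10^8,\qquad K=\ell^2,\qquad z=1/20.
\]
The first four only control error terms, and we have not tried to make them reasonable.

\subsection{The reduction}

\begin{definition}[Gadget]
A gadget has four \emph{ports} $p^+,p^-,q^+,q^-$ and four \emph{sides}. Two sides are \emph{rails}: a path $P$ from $p^+$ to $p^-$ and a path $Q$ from $q^+$ to $q^-$, each consisting of $k$ edges of length $2/k$. The other two sides are \emph{rungs}: edges $r^+=\{p^+,q^+\}$ and $r^-=\{p^-,q^-\}$ of length 1. All vertices of a gadget are cities.
\end{definition}

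Each port will have exactly one edge leaving its gadget, of length 2. We call this edge a \emph{link} at $p^\pm$ and a \emph{tap} at $q^\pm$; see Figure \ref{fig:gadget}.

\begin{figure}[h]
\centering
\begin{tikzpicture}[dot/.style={circle,fill,inner sep=1.6pt},chk/.style={draw,inner sep=3pt}]
\node[dot,label=below:$p^+$] (a) at (0,0) {};
\node[dot,label=below:$p^-$] (b) at (3,0) {};
\node[dot,label=left:$q^+$] (c) at (0,1.2) {};
\node[dot,label=right:$q^-$] (d) at (3,1.2) {};
\node[chk,label=left:check] (e) at (0,2.7) {};
\node[chk,label=right:check] (f) at (3,2.7) {};
\draw[line width=2pt] (a)--node[below]{$P$: 2}(b);
\draw[line width=2pt] (c)--node[above]{$Q$: 2}(d);
\draw (a)--node[left]{$r^+$: 1}(c);
\draw (b)--node[right]{$r^-$: 1}(d);
\draw (c)--node[left]{tap: 2}(e);
\draw (d)--node[right]{tap: 2}(f);
\draw (a)--node[below]{link: 2}(-3,0);
\draw (b)--node[below]{link: 2}(6,0);
\end{tikzpicture}
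\caption{A gadget, with lengths. The thick sides are the rails, which are densely filled with cities.}\label{fig:gadget}
\end{figure}

Consider a system of $m$ equations in which the variable $x_v$ occurs $d_v\ge1$ times. Algorithm \ref{alg:reduction} builds the graph $G$.

\begin{algorithm}[h]
\caption{A Randomized Reduction from Linear Equations to Metric TSP}\label{alg:reduction}
\begin{algorithmic}[1]
\State For each variable $x_v$, arrange $L_v=2Kd_v$ gadgets in a cyclic order, the \emph{ring} of $v$. Join consecutive gadgets by a link, alternately between their $p^+$ ports and between their $p^-$ ports.
\State For each equation $x_ux_vx_w=s$ and each of the four sign triples with $\sigma_u\sigma_v\sigma_w=-s$, create $K$ vertices called \emph{checks}. Give each of them three \emph{slots}, of types $(u,\sigma_u)$, $(v,\sigma_v)$, and $(w,\sigma_w)$.
\State Independently for each type $(v,\sigma)$, choose a uniformly random bijection from the ports $q^\sigma$ in the ring of $v$ to the slots of type $(v,\sigma)$. Join each such port by a tap to the check that owns its slot.
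\State Add a vertex called the \emph{hub} and join it to every check by an edge of length 10. The checks and the hub are not cities.
\end{algorithmic}
\end{algorithm}

Each occurrence of $x_v$ creates $2K$ slots of each sign. Hence there are exactly $L_v$ slots of type $(v,\sigma)$, and the bijections exist. The numbers of gadgets and checks are
\[
N=\sum_vL_v=6Km\qquad\text{and}\qquad M=4Km=\tfrac23N.
\]
In particular, $G$ has size linear in $m$.

\subsection{Configurations and penalties}

\begin{definition}[Configuration]
A \emph{configuration} $\omega$ labels every port as odd or even, so that the two ends of each link get the same label and each gadget has an even number of odd ports. The set of odd ports of a gadget is its \emph{pattern}. The \emph{penalty} of a pattern is
\[
0\ \text{ for }\{p^+,q^+\}\text{ and }\{p^-,q^-\},\qquad 2\ \text{ for }\{q^+,q^-\},\qquad 1\ \text{ for the other five patterns.}
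\]
Let $D(\omega)$ be the sum of the penalties of all gadgets. A check is \emph{violated} if an odd number of its three taps end in odd ports. Let $B(\omega)$ be the number of violated checks.
\end{definition}

The set of configurations and the function $D$ do not depend on the random bijections; only $B$ does. Every tour defines a configuration, in which a port is odd exactly when its link or tap is odd.

\begin{lemma}\label{lem:cost}
If a tour $F$ has configuration $\omega$, then
\[
c(F)\ \ge\ 8N+2D(\omega)+10B(\omega)-8N/k-4.
\]
\end{lemma}
\begin{proof}
We distribute the length of $F$ in three steps, never using an edge twice.

\emph{Sides.} The interior vertices of a rail have degree two in $G$, so all edges of a rail have the same parity. An odd rail costs at least 2. In an even rail at most one edge is unused, because otherwise the cities between two unused edges would be cut off. So an even rail costs at least $4-4/k$. We charge the gadget 2 for an odd rail, 4 for an even rail, and 1 for an odd rung. In total this overcharges by at most $8N/k$.

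\emph{Outer edges.} We charge an odd tap, of length 2, to its gadget. We split an odd link equally between its two gadgets, 1 each. The hub edge of a violated check is odd, and these edges account for $10B(\omega)$.

\emph{Islands.} Let $G'$ be the spanning subgraph of $G$ formed by all rail edges and all odd edges. An \emph{island} is a component of $G'$ contained in a single gadget. It consists of either one rail or the whole gadget. Contract the components of $G'$. The remaining edges of $F$ connect all components that contain cities, so we can choose a tree of such edges containing these components, and root it at one of them. Every island other than the root has its own parent edge in this tree. That edge lies outside $G'$, so it has not been charged, and $F$ uses it at least twice. If the island is one rail, the edge has length at least 1 and we charge the gadget 2. If the island is the whole gadget, the edge is a link or a tap and we charge the gadget 4. We apply the same rule to the root if it is an island, which overcharges by at most 4.

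It remains to add up the charges to one gadget. Its odd sides must have odd degree exactly at the ports in its pattern. As the sides form a four-cycle, there are two possibilities for each pattern, and they are complementary. The table lists all of them, for $\sigma\in\{+,-\}$.
\[
\begin{array}{c|c|ccc|c}
\text{pattern}&\text{odd sides}&\text{sides}&\text{outer edges}&\text{islands}&\text{total}\\\hline
\{p^\sigma,q^\sigma\}&P,Q,r^{-\sigma}&5&3&0&8\\
&r^\sigma&9&3&0&12\\\hline
\{p^\sigma,q^{-\sigma}\}&P,r^{-\sigma}&7&3&0&10\\
&Q,r^\sigma&7&3&0&10\\\hline
\{p^+,p^-\}&P&6&2&2&10\\
&Q,r^+,r^-&8&2&0&10\\\hline
\{q^+,q^-\}&Q&6&4&2&12\\
&P,r^+,r^-&8&4&0&12\\\hline
\text{all four ports}&P,Q&4&6&0&10\\
&r^+,r^-&10&6&0&16\\\hline
\emptyset&P,Q,r^+,r^-&6&0&4&10\\
&\text{none}&8&0&2+2&12
\end{array}
\]
In every row the total is at least $8$ plus twice the penalty of the pattern.
\end{proof}

\section{The nearly satisfiable case}\label{sec:yes}

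\begin{lemma}\label{lem:yes}
In the \textsc{Yes} case, $\OPT\le8.00001N$ with probability at least $0.9$.
\end{lemma}
\begin{proof}
Fix an assignment $x$ that violates at most $\epsilon m$ equations. In the ring of $v$, put $\sigma=x_v$ and take once each rail, each rung $r^{-\sigma}$, each link between $p^\sigma$ ports, and each tap at a $q^\sigma$ port. These edges have total length $8N$, and every vertex of a gadget has degree two in them.

Call the slots of the types $(v,x_v)$ \emph{active}; these are the slots whose taps we took. For a check with signs $\sigma_u,\sigma_v,\sigma_w$ and $j$ active slots,
\[
(-1)^j=(-\sigma_ux_u)(-\sigma_vx_v)(-\sigma_wx_w)=s\,x_ux_vx_w.
\]
So $j$ is even exactly when $x$ satisfies the equation of the check. Add the hub edge of each of the at most $\epsilon M$ checks with $j$ odd, and call the result $F_0$. All vertices other than the hub have even degree in $F_0$, and hence so does the hub.

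Every component of $F_0$ that contains a city but not the hub is a cycle. It passes through a check, since each gadget has one tap in $F_0$. We turn $F_0$ into a tour by adding two copies of one hub edge for each such cycle, at a cost of 20 per cycle.

We now bound the number of these cycles. In $F_0$, the ring of $v$ breaks into $L_v/2$ paths, each of the form tap, gadget, link, gadget, tap. Through the random bijection, these paths induce a uniformly random perfect matching on the $L_v\ge2K$ active slots of $v$. The matchings of different variables are independent.

Start from a check with exactly two active slots and leave through one of them. Reveal the partner of that slot. If the check we arrive at has exactly two active slots, leave through its other one, and continue in this way. In each of the first $\ell$ steps the partner is uniform over at least $2K-2\ell$ slots, of which at most one belongs to the starting check. So the starting check lies on one of our cycles with at most $\ell$ checks with probability at most $\ell/(2K-2\ell)\le1/\ell$. At most $M/\ell$ of the cycles have more than $\ell$ checks. The expected number of cycles is thus at most $2M/\ell$, and by Markov's inequality there are at most $20M/\ell$ with probability at least $0.9$. In that event
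\[
\OPT\le8N+10\epsilon M+400M/\ell\le8.00001N.\qedhere
\]
\end{proof}

\section{A first moment bound in the balanced case}\label{sec:balanced}

From here on we assume the \textsc{No} case. By Lemma \ref{lem:cost}, our goal is to show that $D(\omega)+5B(\omega)$ is large for all configurations simultaneously. We do this by showing that
\[
Z=\sum_\omega z^{D(\omega)+5B(\omega)}
\]
has exponentially small expectation over the random bijections.

\begin{definition}[Bias]
The \emph{bias} $b_v\in[-1,1]$ of a configuration at $v$ is the fraction of even ports minus the fraction of odd ports, among the $2L_v$ ports $q^\pm$ in the ring of $v$. A configuration is \emph{balanced} if $b_v=0$ for all $v$.
\end{definition}

Bias matters because a check whose three taps are all even is never violated. We prove the next two lemmas for arbitrary bias, and then apply them to balanced configurations as a warmup.

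\subsection{Satisfying the checks}

\begin{lemma}\label{lem:checks}
For every fixed configuration $\omega$,
\[
\E{z^{5B(\omega)}}\le e^{-0.46209N}\prod_v(L_v+1)^2\exp\left(\tfrac23L_v|b_v|^3\right).
\]
\end{lemma}
\begin{proof}
Give each port the value $+1$ if it is even and $-1$ if it is odd. The average value of the ports $q^\sigma$ in the ring of $v$ can be written as $b_v-\sigma a_v$, for a number $a_v\in[-1,1]$ that does not depend on $\sigma$.

The bijection of type $(v,\sigma)$ distributes the values of these ports over the $L_v$ slots in uniformly random order. Apply Lemma \ref{lem:iid} to each type in turn. At the price of a factor $\prod_v(L_v+1)^2$, we may assume that all slots receive independent values, with mean $b_v-\sigma a_v$ for type $(v,\sigma)$.

The checks are now independent. A check with signs $\sigma_u,\sigma_v,\sigma_w$ is not violated with probability $\frac12(1+g)$, where
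\[
g=(b_u-\sigma_ua_u)(b_v-\sigma_va_v)(b_w-\sigma_wa_w).
\]
It therefore contributes a factor of at most $\frac12(1+g)+z^5$ to the expectation.

Average $g$ over the four sign triples with $\sigma_u\sigma_v\sigma_w=-s$. Any product of one or two of the signs averages to zero, so the result is $b_ub_vb_w+s\,a_ua_va_w$. Next average over the equations, using $b_ub_vb_w\le\frac13(|b_u|^3+|b_v|^3+|b_w|^3)$ and Lemma \ref{lem:frac}. Since $d_v/(3m)=L_v/N$, the mean $\bar g$ of $g$ over all checks satisfies
\[
\bar g\le\frac1N\sum_vL_v|b_v|^3+2\epsilon.
\]
By the AM--GM inequality, the product of the $M$ factors is at most
\[
\left(\frac{1+\bar g}2+z^5\right)^M\le2^{-M}\exp\left(M(\bar g+2z^5)\right).
\]
The lemma follows from $M=\frac23N$, $\frac23\ln2>0.462098$, and $\frac43(\epsilon+z^5)<0.000002$.
\end{proof}

\subsection{Counting configurations}

Links never leave a ring, so a configuration is a free choice of one configuration for each ring. Below, $\omega_v$ ranges over the configurations of the ring of $v$.

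\begin{lemma}\label{lem:transfer}
For $y>0$, let $\rho(y)$ be the spectral radius of
\[
A_y=\begin{pmatrix}zy+z^2/y&1+z\\1+z&zy+z/y\end{pmatrix}.
\]
Then $\sum_{\omega_v}z^{D(\omega_v)}y^{L_vb_v}\le2\rho(y)^{L_v}$. Moreover, $\rho(1)<e^{0.11914}$.
\end{lemma}
\begin{proof}
A gadget contributes $1$ to $L_vb_v$ if $q^+$ and $q^-$ are both even, $-1$ if they are both odd, and $0$ otherwise. Fix the labels of its ports $p^+$ and $p^-$, and sum its weight over the two patterns that agree with these labels.
\begin{itemize}
\item If both are even, the patterns $\emptyset$ and $\{q^+,q^-\}$ give $zy+z^2/y$.
\item If both are odd, the patterns $\{p^+,p^-\}$ and $\{p^+,p^-,q^+,q^-\}$ give $zy+z/y$.
\item If only $p^\sigma$ is odd, the patterns $\{p^\sigma,q^\sigma\}$ and $\{p^\sigma,q^{-\sigma}\}$ give $1+z$.
\end{itemize}
These are the entries of $A_y$. The matrix is symmetric, so the alternating orientation of the gadgets along the ring makes no difference. Summing over the labels of the links gives $\operatorname{tr}A_y^{L_v}\le2\rho(y)^{L_v}$.

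For $y=1$, the diagonal entries are $0.0525$ and $0.1$ and the off-diagonal entries are $1.05$. Hence
\[
\rho(1)=0.07625+\sqrt{1.05^2+0.02375^2}<1.12652<e^{0.11914}.\qedhere
\]
\end{proof}

Combining the two lemmas with $y=1$, the balanced configurations contribute at most
\[
e^{(0.11914-0.46209)N}\prod_v2(L_v+1)^2
\]
to $\E{Z}$. The product is negligible because the rings are long. So with high probability every balanced configuration has $D+5B$ at least roughly $0.34295N/\ln20\approx0.1145N$. This corresponds to an extra length of about $0.229N$.

\section{General case}\label{sec:general}

A biased ring gains a factor of $\exp(\frac23L_v|b_v|^3)$ in Lemma \ref{lem:checks}. This gain is tiny for small bias, because it is cubic. Large bias requires many penalized gadgets. The next lemma combines the two facts.

\begin{lemma}\label{lem:bias}
For every variable $x_v$,
\[
\sum_{\omega_v}z^{D(\omega_v)}\exp\left(\tfrac23L_v|b_v|^3\right)\le6e^{0.11937L_v}.
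\]
\end{lemma}
\begin{proof}
Write $L=L_v$, $b=b_v$, and $y=2.1$. We first observe that
\[
\tfrac23|b|^3\le0.00023+\max\{0,|b|-0.07\}\ln y.
\]
For $|b|\le0.07$ this holds because $\frac23(0.07)^3<0.00023$. At $|b|=1$ it holds because $0.93\ln2.1>0.68$. In between it follows by convexity. Consequently
\[
\exp\left(\tfrac23L|b|^3\right)\le e^{0.00023L}\left(1+y^{-0.07L}\left(y^{Lb}+y^{-Lb}\right)\right).
\]
By Lemma \ref{lem:transfer}, the sum in the statement is at most
\[
2e^{0.00023L}\left(\rho(1)^L+\left(y^{-0.07}\rho(y)\right)^L+\left(y^{-0.07}\rho(1/y)\right)^L\right).
\]
Every row sum of $A_y$ and $A_{1/y}$ is at most $1.05+0.105+0.024<1.18$, and $y^{0.07}>1.05$. So both $y^{-0.07}\rho(y)$ and $y^{-0.07}\rho(1/y)$ are less than $1.18/1.05<1.124<e^{0.11914}$. Each of the three terms in parentheses is therefore at most $e^{0.11914L}$.
\end{proof}

\begin{lemma}\label{lem:no}
In the \textsc{No} case, $\OPT\ge8.22869N$ with probability at least $0.9$.
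\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:checks} to each term of $Z$. The resulting sum factors over the rings, and Lemma \ref{lem:bias} bounds each factor. Since $L_v\ge2K$, we have $6(L_v+1)^2\le e^{0.00001L_v}$. This gives
\[
\E{Z}\le e^{-0.46209N}\prod_v6(L_v+1)^2e^{0.11937L_v}\le e^{-0.34271N}.
\]
If some configuration has $D(\omega)+5B(\omega)\le0.11435N$, then $Z\ge20^{-0.11435N}\ge e^{-0.34257N}$. By Markov's inequality this happens with probability at most $e^{-0.00014N}<0.1$. Otherwise, Lemma \ref{lem:cost} shows that every tour has length at least
\[
8N+0.2287N-8N/k-4\ge8.22869N,
\]
where we used $k=10^6$ and $N\ge6K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a polynomial time algorithm finds a tour of length at most $\frac{36}{35}\OPT$. If it is randomized, we may assume by repetition that it succeeds with probability at least $0.9$. Given a system of equations, run Algorithm \ref{alg:reduction}, apply the approximation algorithm to the resulting metric, and accept if the tour is shorter than $8.22869N$.

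Since $\frac{36}{35}\cdot8.00001<8.2286$, Lemma \ref{lem:yes} shows that we accept with probability at least $0.8$ in the \textsc{Yes} case. By Lemma \ref{lem:no}, we accept with probability at most $0.1$ in the \textsc{No} case. Theorem \ref{thm:hastad} then gives $\NP\subseteq\mathsf{BPP}$, which implies $\NP=\RP$ \cite{Ko82}.
\end{proof}

\begin{remark}
The only random step of the reduction is the choice of the bijections. It is natural to try to fix them by the method of conditional expectation, as \cite{KKO22} does for the max entropy algorithm. Here that would require estimating $Z$ after some of the taps have been attached, and we do not know how to do so efficiently. Whether the factor $\frac{36}{35}$ can be ruled out assuming only $\mathsf P\ne\NP$ remains open.
\end{remark}

\end{document}
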